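# Cycle covers of bridgeless graphs: below the 5/3 barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bermond, Jackson and Jaeger (1983) and Alon and Tarsi (1985) proved that every bridgeless graph with $m$ edges has a cycle cover of length at most $5m/3$. We prove the bound $(5/3-\varepsilon)m$ for an absolute constant $\varepsilon>0$. The cover uses three even subgraphs, and the result holds for arbitrary nonnegative edge weights. We also prove Fan's 2017 conjecture on 4-flows.

## 1. Introduction

Graphs are finite and may have loops and parallel edges. A *circuit* is a connected 2-regular graph. A *cycle* is an edge set in which every vertex has even degree. A *cycle cover* is a family of cycles covering all edges, and its *length* is the sum of their sizes. Since cycles decompose into circuits, one may equally use circuits.

### Previous results

The Shortest Cycle Cover Conjecture of Alon and Tarsi [1] says that every bridgeless graph with $m$ edges has a cycle cover of length at most $7m/5$. The best general constant has remained $5/3$, due to Bermond, Jackson and Jaeger [2] and Alon and Tarsi [1]. Fan [5] treated the weighted case.

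Better constants are known when vertices of degree two are restricted.

- Kaiser, Král', Lidický, Nejedlý and Šámal [11] obtained $44/27$ for minimum degree three. This was improved in [7, 16].
- Kompišová and Lukoťka [12] obtained $1.6148m+0.0741n_2$, where $n_2$ counts the vertices of degree two. This beats $5m/3$ when $n_2$ is below about $0.7m$.

These results do not improve the general constant, because subdividing edges simulates arbitrary weights.

Other improvements are conditional. Tutte's 5-flow conjecture would give $8/5$ [10], and the Berge–Fulkerson conjecture would give $22/15$ [8]. OpenAI's recent cycle double cover theorem (see [13]) provides eight cycles, and discarding the largest gives only $7/4$.

The constant $5/3$ is also an input to bounds for signed graphs, including the $19/6$ bound of Wu and Ye [17].

### New results

**Theorem 1.** Let $G$ be a bridgeless graph and $w:E(G)\to\mathbb R_{\ge0}$. Then $E(G)$ can be covered by three cycles of total weight at most
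$$\left(\tfrac53-10^{-8}\right)w(E(G)).$$

To our knowledge, this is the first improvement of the general constant since 1983. The gain is small and has not been optimized. The $7/5$ conjecture remains open.

**Theorem 2 (Fan's conjecture [7]).** Let $C$ be a circuit of a graph $G$ such that $G/C$ has a nowhere-zero 4-flow. Then $G$ has a 4-flow that is nonzero outside $C$ and vanishes on fewer than $|E(C)|/4$ edges of $C$.

This was known for $|E(C)|\le19$ by Fan, for $|E(C)|\le27$ by Wang, Lu and Zhang, and for $|E(C)|\le35$ by Song, Li and Wang (see [16]). We prove a weighted and quantitative form.

### Outline

A standard proof of the $5/3$ bound takes a heavy 2-factor and an $\mathbb F_2^2$-flow that is nonzero outside it. That proof is tight only when the four flow values have equal weight on every circuit of the 2-factor. We show that a constant proportion of imbalance can always be achieved.

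Section 3 handles weight concentrated on few edges of a circuit, by a level-crossing argument. Section 5 handles weight spread over many edges, using matroid union and minimum $T$-joins, under connectivity assumptions. Sections 4 and 6 remove these assumptions.

## 2. Preliminaries and the main reduction

Unless another group is named, a *flow* is an $\mathbb F_2^2$-flow. We write it as a pair $\varphi=(x,y)$ of cycles, identified with their indicator functions.

For a vertex set $X$, let $d(X)$ be the number of edges with exactly one end in $X$. The graph $H/X$ is obtained by identifying $X$ to one vertex and deleting the edges inside $X$. A graph is *admissible* if $d(X)\notin\{1,3\}$ for all $X$. Two edges are *in series* if every cycle contains both or neither.

We use the minimax theorem, matroid duality, the matroid greedy algorithm and the following classical results (see [14, 18]).

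- **Tutte.** For an abelian group $A$ of order $k$, a graph has a nowhere-zero $A$-flow if and only if it has a nowhere-zero $k$-flow. In particular, a graph with a nowhere-zero $\mathbb Z_3$-flow has a nowhere-zero $\mathbb F_2^2$-flow.
- **Tutte and Nash-Williams.** A graph has two edge-disjoint spanning trees if every partition of its vertices into $p$ parts has at least $2(p-1)$ crossing edges.
- **Edmonds [3].** In a bridgeless cubic graph, the constant vector $1/3$ is a convex combination of perfect matchings.
- **Edmonds and Johnson [4].** A $T$-join is an edge set whose set of odd-degree vertices is $T$. If $d(X)\ge3$ whenever $|X\cap T|$ is odd, then for any nonnegative edge weights some $T$-join has at most one third of the total weight.
- **Matroid union.** The union of matroids with rank functions $r_1,r_2$ has rank function $A\mapsto\min_{L\subseteq A}\bigl(|A\setminus L|+r_1(L)+r_2(L)\bigr)$.

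### Rings

A *ring* at a vertex $v$ of degree at least two is a cyclic order of the half-edges at $v$, together with a nonnegative weight on each *corner*, that is, each gap between consecutive half-edges. Let $w(v)$ be the total weight of these corners, and put $w(S)=\sum_{v\in S}w(v)$.

*Expanding* $v$ replaces it by a circuit $C_v$ with one vertex for each half-edge. The edges of $C_v$ are the corners. A flow $\varphi=(x,y)$ extends to $C_v$ in exactly four ways, which differ by constants.

Let $m_v(\varphi)$ be the minimum, over these extensions, of the weight of the corners with value zero. Define the *imbalance*
$$I_v(\varphi)=\Bigl|\sum_{c\in E(C_v)}w(c)(-1)^{x(c)}\Bigr|,$$
which does not depend on the extension. One of the two values of $x$ has weight $(w(v)-I_v(\varphi))/2$, and this weight is divided between two flow values. Hence
$$m_v(\varphi)\le\tfrac14\bigl(w(v)-I_v(\varphi)\bigr).\tag{1}$$

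Put $\eta=1/(1.2\cdot10^6)$ and $\delta=\eta/18$.

**Theorem 3.** Every admissible graph $H$ with a ring at each vertex has a nowhere-zero flow $\varphi$ such that
$$\sum_v m_v(\varphi)\le\tfrac14(1-\delta)\,w(V(H)).$$

**Proof of Theorem 1 from Theorem 3.** This is the classical construction [2, 5].

Delete isolated vertices, and expand every other vertex into a circuit of weight zero. The resulting graph is cubic and bridgeless, and its cycle covers restrict to cycle covers of $G$. So assume $G$ is cubic, and write $E=E(G)$.

Express the vector $1/3$ as a convex combination of perfect matchings with positive coefficients. Every perfect matching meets every 3-edge-cut, so those in the combination meet each such cut exactly once. Choose one of them, $M$, with $w(M)\le w(E)/3$, and let $F=E\setminus M$.

Contracting the edges of $F$ gives an admissible graph whose rings are the circuits of $F$. By Theorem 3, $G$ has a flow $(x,y)$ whose zero set $Z$ lies in $F$ and satisfies $w(Z)\le(1-\delta)w(F)/4$.

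The cycles $x+F$, $y+F$ and $x+y+F$ cover $M$ twice, $F\setminus Z$ once and $Z$ three times. Their total weight is
$$2w(E)-w(F)+2w(Z)\le2w(E)-\tfrac{1+\delta}{2}\,w(F)\le\left(\tfrac53-\tfrac\delta3\right)w(E).$$
Finally, $\delta/3>10^{-8}$. ∎

### Two standard lemmas

The first is Jaeger's two-tree argument [9]. The second is a special case of Zhang's splitting lemma [19].

**Lemma 4.** Let $K,K'$ be edge-disjoint spanning trees of $H[S]$. Every nowhere-zero flow of $H/S$ extends to a nowhere-zero flow $(x,y)$ of $H$ with $y=1$ on $E(H[S])\setminus K$.

*Proof.* Set $y=1$ on $E(H[S])\setminus K$, and choose $y$ on $K$ to correct all parities. Do the same for $x$ using $K'$. ∎

**Lemma 5.** Let $s$ be a loopless vertex of degree at most four in an admissible graph $H$. The edges at $s$ can be paired so that deleting $s$ and joining each pair into a single edge gives an admissible graph.

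*Proof.* The degree is $0$, $2$ or $4$, and the first two cases are immediate. Let $u_1,\dots,u_4$ be the other ends of the edges at $s$. For $X\subseteq V(H)-s$, let $d_0(X)$ be its cut size in $H-s$, and let $N(X)=\{i:u_i\in X\}$.

Call $X$ odd if $d(X)$ is odd. Applying admissibility to $X$ and $X\cup\{s\}$, every odd $X$ satisfies
$$d_0(X)+\min\bigl(|N(X)|,\,4-|N(X)|\bigr)\ge5.$$
For any $X$, the left side is its cut size after splitting, unless $N(X)$ is one of the chosen pairs. In that case the new size is $d_0(X)$.

Suppose both $12|34$ and $13|24$ fail. Taking complements in $V(H)-s$ if necessary, there are odd sets $X,Y$ with $N(X)=\{1,2\}$, $N(Y)=\{1,3\}$ and $d_0(X),d_0(Y)\le3$.

Each of the four regions determined by $X,Y$ has $|N|=1$, and two opposite regions are odd. These two each have $d_0\ge4$. But the cut sizes of opposite regions sum to at most $d_0(X)+d_0(Y)\le6$, a contradiction. ∎

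Splitting preserves the half-edges, and hence the rings, at all other vertices. A nowhere-zero flow of the split graph lifts to one of $H$.

## 3. Few weighted edges, and Fan's conjecture

**Lemma 6.** Let $C$ be a circuit of $G$, and suppose the set $\Omega$ of flows that are nonzero outside $C$ is nonempty. Let $w:E(C)\to\mathbb R_{\ge0}$ be positive on at most $k$ edges, where $k\ge1$. For $(x,y)$ uniform in $\Omega$,
$$\mathbb E\,\Bigl|\sum_{e\in E(C)}w(e)(-1)^{x(e)}\Bigr|\ge\frac{w(C)}{2k^2}.$$

*Proof.* We may assume the edges of positive weight are $e_1,\dots,e_k$, in cyclic order. Put $z=x+y$ and
$$X_i=(-1)^{x(e_i)},\qquad Y_i=(-1)^{y(e_i)},\qquad Z_i=(-1)^{z(e_i)}.$$
The distribution is invariant under permutations of $x,y,z$.

Let $G_y$ be the subgraph with edge set $E(C)\cup y$. Given $y$, the possible $x$ are exactly the cycles containing every edge outside $G_y$. Thus adding a cycle of $G_y$ to both $x$ and $z$ preserves the distribution conditional on $y$.

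Let $\pi_y$ be the partition of $\{1,\dots,k\}$ given by being in series in $G_y$. It has two properties.

1. *$Y_i$ is constant on each class.* This holds because $y$ is a cycle of $G_y$.
2. *The partition is noncrossing:* if $a<b<c<d$, $a\sim c$ and $b\sim d$, then $a\sim b$. Indeed, distinct edges $e,f$ of $C$ are in series exactly when no path of $G_y-E(C)$ joins the two components of $C-\{e,f\}$. So no such path joins any two of the four components of $C-\{e_a,e_b,e_c,e_d\}$.

The same statements hold with $y$ and $z$ exchanged.

The *span* of a class $B$ is the interval $[\min B,\max B]$. In a noncrossing partition, any two spans are nested or disjoint, and the smallest span containing an index is that of its own class. In particular, some class is an interval.

Define a walk by $h_0=0$ and $h_i=h_{i-1}+w(e_i)Z_i$. For real $t\notin\{h_0,\dots,h_k\}$, put
$$J(t)=\{i:t\text{ lies between }h_{i-1}\text{ and }h_i\},\qquad p(t)=\sum_{i\in J(t)}X_i.$$
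We estimate $\mathbb E\int|p(t)|\,dt$ in two ways.

**Lower bound.** Condition on $z$, which fixes the walk, and take $t$ with $J(t)\ne\emptyset$. Successive crossings of level $t$ have opposite directions. Hence consecutive members of $J(t)$ have opposite signs $Z_i$, and lie in different classes of $\pi_z$.

The restriction of $\pi_z$ to $J(t)$ is noncrossing, so one of its classes is an interval of $J(t)$. This class must be a singleton $\{i\}$.

For every other $j\in J(t)$, some cycle of $G_z$ contains exactly one of $e_i,e_j$. Therefore $\mathbb E[X_iX_j\mid z]=0$, and
$$\mathbb E\bigl[\,|p(t)|\mid z\bigr]\ge\mathbb E[X_i\,p(t)\mid z]=1.$$
The range of the walk has length at least $\max_iw(e_i)$. Consequently,
$$\mathbb E\int|p(t)|\,dt\ge w(C)/k.\tag{2}$$

**Upper bound.** Condition instead on $y$. Put $\theta_i(t)=\mathbf 1[t>h_i]$. Since $X_i=Y_iZ_i$,
$$p=\sum_iY_i(\theta_{i-1}-\theta_i).$$

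For a class $B$ of $\pi_y$, let $\gamma_B$ be its $Y$-value minus the $Y$-value of the class with the smallest span strictly containing its span. Subtract zero if there is no such class. Then $|\gamma_B|\le2$, and $Y_i$ is the sum of $\gamma_B$ over the spans containing $i$. Telescoping on each span gives
$$\int|p(t)|\,dt\le2\sum_{\text{spans }[a,b]}|h_b-h_{a-1}|.\tag{3}$$

Fix a span $[a,b]$ and an index $j\notin[a,b]$. Some cycle of $G_y$ contains exactly one of $e_j,e_a$. Adding $C$ if necessary, we obtain a cycle containing $e_j$ and neither $e_a$ nor $e_b$. Choose a circuit $Q$ through $e_j$ inside this cycle.

If $a<b$, the two paths of $C-\{e_a,e_b\}$ lie in different components of $G_y-\{e_a,e_b\}$. So in all cases $Q$ avoids $e_a,\dots,e_b$. Adding $Q$ reverses $Z_j$ and fixes $Z_a,\dots,Z_b$. As this applies to every $j\notin[a,b]$,
$$\mathbb E[h_k\mid y,Z_a,\dots,Z_b]=h_b-h_{a-1}.$$

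By Jensen's inequality, $\mathbb E[\,|h_b-h_{a-1}|\mid y]\le\mathbb E[\,|h_k|\mid y]$. There are at most $k$ spans, so (2) and (3) give
$$w(C)/k\le2k\,\mathbb E|h_k|.$$
The symmetry between $x$ and $z$ completes the proof. ∎

**Proof of Theorem 2.** A nowhere-zero flow of $G/C$ extends over $C$, so $\Omega\ne\emptyset$. Give $C$ any nonnegative weights with $w(C)>0$. By Lemma 6, some flow in $\Omega$ does not give the four values equal weight on $C$.

Add a constant along $C$ so that the lightest value becomes zero. The zero set then has weight less than $w(C)/4$. Tutte's theorem, applied to the support, gives an integer 4-flow with the same zero set. Unit weights give the statement. ∎

## 4. Biasing a single vertex

The next lemma combines Fan's use of 3-flows [6] with the ordering argument from Seymour's 6-flow theorem [15].

**Lemma 7.** Let $H$ be admissible, with a ring at $v$. There is a random nowhere-zero flow $(x,y)$ of $H$, together with an extension to $C_v$, such that
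$$\mathbb E(-1)^{x(c)}=\tfrac19\qquad\text{for every corner }c\text{ at }v.$$

*Proof.* Use induction on $|V(H)|$. Loops away from $v$ can be given any nonzero value and ignored.

If some $S\subseteq V(H)-v$ with $|S|\ge2$ induces a graph with two edge-disjoint spanning trees, contract $S$ and use Lemma 4. If a vertex other than $v$ has degree at most four, use Lemma 5. Both reductions preserve admissibility, and lifting a flow preserves its values at $v$. So assume neither applies.

Every $S\subseteq V(H)-v$ with $|S|\ge2$ then induces fewer than $2|S|-2$ edges, since a minimal counterexample would satisfy the Tutte–Nash-Williams condition. Thus every nonempty $S\subseteq V(H)-v$ contains a vertex of degree at most three in $H[S]$. That vertex has at least two edges leaving $S$.

We can therefore order $V(H)-v$ as $u_1,\dots,u_n$ and reserve, for each $u_i$, two edges to $\{v,u_1,\dots,u_{i-1}\}$.

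Orient $H$ and give every unreserved edge the value $1\in\mathbb Z_3$. Every element of $\mathbb Z_3$ is a sum of two nonzero elements. So for $i=n,\dots,1$ we can give the reserved edges of $u_i$ nonzero values that balance $u_i$. Conservation at $v$ follows, and we have a nowhere-zero $\mathbb Z_3$-flow.

This flow has three extensions to $C_v$, whose zero sets partition the corners. Choose one uniformly. By Tutte's theorem there is an $\mathbb F_2^2$-flow with the same support. Permute its three nonzero values uniformly at random. For each corner $c$,
$$\mathbb E(-1)^{x(c)}=\tfrac13+\tfrac23\cdot\left(-\tfrac13\right)=\tfrac19.\qquad∎$$

## 5. The case without cut vertices

Throughout this section, $H$ has a nowhere-zero flow, and $U$ is a nonempty set of loopless vertices with rings. Edges with exactly one end in $U$ are *boundary edges*. We assume:

**(A)** $d(U)\le4$, and $d(X)\ge5$ whenever $\emptyset\ne X\subsetneq U$.

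**(B)** Let $v\in U$. If $d(U)=0$, then $H[U]-v$ is connected. If $d(U)>0$, then every component of $H[U]-v$ is incident with a boundary edge.

**Proposition 8.** $H$ has a nowhere-zero flow $\varphi$ with $\sum_{v\in U}I_v(\varphi)\ge\eta\,w(U)$.

By (A), a partition of $U$ into $p\ge2$ parts has at least $(5p-4)/2\ge2(p-1)$ crossing edges. So (A) alone implies that $H[U]$ has two edge-disjoint spanning trees.

### 5.1 A matroid on the corners

Obtain $\Gamma$ by expanding every vertex of $U$ and then deleting the vertices outside $U$. Its edge set $E$ consists of the corners and $E(H[U])$.

Call a set $R$ of corners *free* if $\Gamma-K-R$ is connected for some spanning tree $K$ of $H[U]$.

Consider the union of the cycle matroids of $\Gamma$ and $H[U]$, with corners regarded as loops in the latter. Since $H[U]$ has two edge-disjoint spanning trees, the bases of the union are the disjoint unions of a spanning tree of $\Gamma$ and a spanning tree of $H[U]$. Hence the free sets are exactly the sets of corners that are independent in the dual matroid.

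The rank of a set $A$ of corners in this dual is
$$r(A)=|A|+2+\min_{L\subseteq E\setminus A}\bigl(|E\setminus(A\cup L)|-p(L)-q(L)\bigr).\tag{4}$$
Here $p(L)$ counts the components of $(V(\Gamma),L)$, and $q(L)$ counts those of $(U,L\cap E(H[U]))$.

Let $n(A)$ be the number of rings that $A$ meets. For each such ring $C_v$, call the components of $C_v-A$ the *arcs of $v$*. There are $|A|$ arcs in total.

The *terminals* of a component $D$ of $\Gamma-A$ are the arcs in $D$ and the boundary edges incident with $D$. Let $\ell(D)$ be their number. Writing $a^+=\max(a,0)$, put
$$\Phi(A)=\sum_D(\ell(D)-2)^+.$$

Condition (B) is used through the following observation.

**(O)** *If a component $D$ of $\Gamma-A$ contains an arc of $v$, and all its terminals are arcs of $v$, then $d(U)=0$ and $D=\Gamma-A$.*

To see this, take an edge of $H$ at such an arc. It is neither a loop nor a boundary edge, so it leads to a component $Y$ of $H[U]-v$. Since $D$ has no other terminals, all rings of $Y$ are disjoint from $A$, lie in $D$, and have no boundary edges. By (B), $d(U)=0$ and $Y=H[U]-v$. Every arc of $v$ has an edge to $Y$, which proves (O).

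**Lemma 9.** For every nonempty set $A$ of corners,
$$2r(A)-|A|\ge\tfrac13\Phi(A)-2n(A).$$

*Proof.* This is immediate if $|A|=1$ and $d(U)=0$. Otherwise every component $D$ of $\Gamma-A$ has $\ell(D)\ge2$. Indeed, $D$ contains an arc because $\Gamma$ is connected, and (O) excludes $\ell(D)=1$.

Choose $L$ attaining the minimum in (4). We may assume it contains every corner outside $A$, since adding a corner cannot increase the expression.

Call the components of $(V(\Gamma),L)$ *parts*. For a part $P$, let $j(P)$ count its arcs. Let $\mu(P)$ count the edges of $H$, including boundary edges, with exactly one end in $P$. Then
$$\sum_Pj(P)=|A|,\qquad\sum_P\mu(P)\le2|E\setminus(A\cup L)|+4.$$

Also $q(L)\le n(A)+\#\{P:j(P)=0\}$. This is because a component counted by $q(L)$ either contains a vertex whose ring meets $A$, or corresponds to a part without arcs. Substituting into (4),
$$2r(A)-|A|\ge\sum_{j(P)>0}\bigl(j(P)+\mu(P)-2\bigr)+\sum_{j(P)=0}\bigl(\mu(P)-4\bigr)-2n(A).$$

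Each term of the first sum is nonnegative, since a part with $\mu(P)=0$ is a whole component of $\Gamma-A$. A part without arcs corresponds to a nonempty proper subset of $U$, so it has $\mu(P)\ge5$. It follows that every part contributes at least $\frac13(j(P)+\mu(P)-2)$.

If a component $D$ of $\Gamma-A$ consists of $b$ parts, at least $b-1$ edges of $H$ join different parts of it. Hence
$$\sum_{P\subseteq D}\bigl(j(P)+\mu(P)-2\bigr)\ge\ell(D)+2(b-1)-2b=\ell(D)-2.$$
Summing over $D$ proves the lemma. ∎

The quantity $\Phi(A)$ can be zero. We obtain a surplus by keeping only a random half of the rings. For $W\subseteq U$, let $A_W$ be the set of corners of $A$ at vertices of $W$.

**Lemma 10.** If $W$ is a uniformly random subset of $U$, then for every set $A$ of corners,
$$\mathbb E\bigl[2r(A_W)-|A_W|\bigr]\ge\frac{|A|-34\,n(A)}{24}.$$

*Proof.* Let $V_A$ be the set of vertices whose rings meet $A$. We may assume $n=|V_A|\ge1$, and replace $W$ by $W\cap V_A$.

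For $v\in V_A$, let $k_v$ be the number of components of $\Gamma-A_{W\cup\{v\}}$ that meet $C_v$. This number is independent of the event $v\in W$. We claim that
$$\sum_{v\in V_A\setminus W}(k_v-2)^+\le\Phi(A_W)\tag{5}$$
and
$$|A_W|\le3\Phi(A_W)+\sum_{v\in W}\bigl(2+(k_v-2)^+\bigr).\tag{6}$$

For (5), consider $v\in V_A\setminus W$ with $k_v\ge3$, and let $D$ be the component of $\Gamma-A_W$ containing $C_v$. By (O), each of the $k_v$ components contains a terminal that is not an arc of $v$. Thus $D$ has $k_v$ terminals that are pairwise separated by $C_v$.

In $D$, contract each arc and each intact ring to a vertex, and attach a new leaf at each terminal. Take a subtree whose leaves are exactly these $\ell(D)$ new vertices. Every $v$ as above with $C_v\subseteq D$ has degree at least $k_v$ in this tree. The sum of $(\deg-2)^+$ over the tree is $\ell(D)-2$. Summing over $D$ gives (5).

For (6), a component with $\ell\ge3$ contains at most $3(\ell-2)$ arcs. For each $v\in W$, at most $\max(k_v,2)$ arcs of $v$ lie in components with $\ell\le2$. Indeed, by (O), such a component contains two arcs of $v$ only if it is the sole component. This proves (6).

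By independence, the sums of $(k_v-2)^+$ over $W$ and over $V_A\setminus W$ have equal expectations. So (5) and (6) give
$$|A|/2\le4\,\mathbb E\,\Phi(A_W)+n.$$

Now apply Lemma 9 to $A_W$. If $A_W=\emptyset$, its inequality fails by at most $\Phi(\emptyset)/3\le2/3$, and this event has probability at most $1/2$. Therefore
$$\mathbb E\bigl[2r(A_W)-|A_W|\bigr]\ge\frac13\left(\frac{|A|}8-\frac n4\right)-n-\frac13\ge\frac{|A|-34n}{24}.\qquad∎$$

### 5.2 From rank to imbalance

List the corners at each $v\in U$ as $c_{v,1},c_{v,2},\dots$ in order of nonincreasing weight. Put
$$t_v=\sum_{i>51}w(c_{v,i}),\qquad t=\sum_{v\in U}t_v.$$

**Lemma 11.** $H$ has a nowhere-zero flow $\varphi$ with $\sum_{v\in U}I_v(\varphi)\ge t/216$.

*Proof.* A *choice* is a pair $(W,K)$, where $W\subseteq U$ and $K$ is a spanning tree of $H[U]$ with $\Gamma-K$ connected.

Each ring is a circuit of $\Gamma-K$, so its edge set is a union of series classes of $\Gamma-K$. The *leader* of such a class is its first corner in the list.

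Let $A_{v,j}=\{c_{v,1},\dots,c_{v,j}\}$. Define
$$f_v(j)=2\,\#\{\text{leaders in }A_{v,j}\}-j\quad\text{if }v\in W,$$
and $f_v(j)=0$ if $v\notin W$.

**Step 1.** *There is a probability distribution on choices such that*
$$g_v(j):=\mathbb E f_v(j)\ge\frac{j-34}{24}\qquad(v\in U,\ 1\le j\le|E(C_v)|).\tag{7}$$

By the minimax theorem, it suffices to find, for any numbers $\lambda_{v,j}\ge0$, a choice with
$$\sum_{v,j}\lambda_{v,j}f_v(j)\ge\sum_{v,j}\lambda_{v,j}\frac{j-34}{24}.$$

Give $c_{v,i}$ the priority $\sum_{j\ge i}\lambda_{v,j}$. For $\tau\ge0$, let $A(\tau)$ be the set of corners with priority greater than $\tau$. Its intersection with $E(C_v)$ is an initial segment of the list, and equals $A_{v,j}$ for a set of $\tau$ of measure $\lambda_{v,j}$.

For each $W$, the greedy algorithm gives a free set $R$ such that $|R\cap A(\tau)_W|=r(A(\tau)_W)$ for all $\tau$. Choose $K$ with $\Gamma-K-R$ connected.

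No two edges of $R$ are in series in $\Gamma-K$. Hence $A_{v,j}$ meets at least $|R\cap A_{v,j}|$ classes, and it contains their leaders. Thus
$$\sum_{v,j}\lambda_{v,j}f_v(j)\ge\int_0^\infty\bigl(2r(A(\tau)_W)-|A(\tau)_W|\bigr)\,d\tau.$$
By Lemma 10, the average of the right side over $W$ is at least
$$\int_0^\infty\frac{|A(\tau)|-34\,n(A(\tau))}{24}\,d\tau=\sum_{v,j}\lambda_{v,j}\frac{j-34}{24}.$$
This proves (7).

**Step 2.** *Discard at most 51 corners of each ring.*

Put $g_v(0)=0$, and let $j_v$ minimize $g_v(j)-j/72$ over $0\le j\le|E(C_v)|$. The minimum is at most zero, so (7) gives $j_v\le51$. For $j\ge j_v$,
$$g_v(j)-g_v(j_v)\ge(j-j_v)/72.$$

For a given choice, let $s_v=\sum_{i>j_v}\pm w(c_{v,i})$, with a plus sign for leaders and a minus sign for other corners. The weights are nonnegative and nonincreasing, so summation by parts gives
$$\mathbb E\bigl[\mathbf 1_{v\in W}\,s_v\bigr]=\sum_{i>j_v}w(c_{v,i})\bigl(g_v(i)-g_v(i-1)\bigr)\ge\frac1{72}\sum_{i>j_v}w(c_{v,i})\ge\frac{t_v}{72}.$$
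Fix a choice $(W,K)$ with $\sum_{v\in W}s_v\ge t/72$.

**Step 3.** *Construct the flow.*

The graph $H[U]-K$ is connected. By Lemma 4, $H$ has a nowhere-zero flow $(x,y)$ with $y=1$ on $E(H[U])\setminus K$. Extend it over the rings. Adding any cycle of $\Gamma-K$ to $x$ keeps it nowhere-zero on $H$.

For each series class $B$ consisting of corners, put
$$a_B=\sum_{c\in B}w(c)(-1)^{x(c)}.$$
Put $a_B=0$ for all other classes.

For a class of corners, $|a_B|$ is at least the weight of its leader minus the weights of its other members. Sum this inequality over the classes at vertices $v\in W$ whose leader has index greater than $j_v$. Any remaining corner with index greater than $j_v$ is a non-leader and appears in $s_v$ with a minus sign. Hence
$$\sum_B|a_B|\ge\sum_{v\in W}s_v\ge t/72.$$

Obtain $\Gamma'$ from $\Gamma-K$ by deleting its bridges and contracting all but one edge in each remaining series class. We identify the edges of $\Gamma'$ with these classes. Its cycles correspond bijectively to those of $\Gamma-K$, and it has no cut of size one or two.

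Let $N=\{B:a_B<0\}$, and let $T$ be the set of odd-degree vertices of $N$ in $\Gamma'$. A set $X$ with $|X\cap T|$ odd has a nonempty cut, which has at least three edges. By Edmonds and Johnson, there is a $T$-join $J$ with
$$\sum_{B\in J}|a_B|\le\tfrac13\sum_B|a_B|.$$

Add the cycle corresponding to $N\triangle J$ to $x$. A class now contributes $|a_B|$ if it is outside $J$, and $-|a_B|$ if it is in $J$. The resulting flow satisfies
$$\sum_{v\in U}I_v\ge\tfrac13\sum_B|a_B|\ge t/216.\qquad∎$$

**Proof of Proposition 8.** Let $\Lambda$ be the maximum of $\sum_{v\in U}I_v(\varphi)$ over all nowhere-zero flows of $H$. Lemma 11 gives $t\le216\Lambda$.

Now choose $\varphi$ uniformly among these flows. For $v\in U$, expand $v$ alone and choose an extension uniformly. This gives the distribution of Lemma 6 for the circuit $C_v$. Apply that lemma with $k=51$ to the weights of the first 51 corners. The other corners change the sum by at most $t_v$, so
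$$\mathbb E\,I_v(\varphi)\ge\frac{w(v)-t_v}{5202}-t_v.$$
Summing over $v$ gives
$$w(U)\le5202\Lambda+5203\,t\le1{,}129{,}050\,\Lambda\le\Lambda/\eta.\qquad∎$$

## 6. Cut vertices and small cuts

We first remove condition (B) and allow loops.

**Proposition 12.** Let $H$ have a nowhere-zero flow. Let $S$ be a nonempty set of vertices with rings, such that $d(S)\le4$ and $d(X)\ge5$ whenever $\emptyset\ne X\subsetneq S$. Then $H$ has a nowhere-zero flow $\varphi$ with $\sum_{v\in S}I_v(\varphi)\ge\delta\,w(S)$.

*Proof.* The graph $H[S]$ is connected. We use a block decomposition in which each loop is a separate block.

- If $d(S)>0$, let $H^*=H/(V(H)\setminus S)$. The contracted vertex lies in a unique block $B_0$.
- If $d(S)=0$, let $H^*=H[S]$, and regard one vertex of $S$ as an additional edgeless block $B_0$.

Root the block tree at $B_0$. The *home* of $v\in S$ is the block containing $v$ that is nearest the root. The other blocks containing $v$ are its *child blocks*. Each block other than $B_0$ is a child block of exactly one vertex. Give $B_0$ depth zero, and give the child blocks of $v$ depth one more than its home.

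Let $X$ be a set of vertices with home $B$, and let $X^+$ consist of $X$ and all its descendant vertices. Then $d_B(X)=d_H(X^+)$. It follows that each block other than $B_0$ is a loop or is 5-edge-connected. It also follows that $V(B_0)\cap S$ satisfies (A) in $B_0$.

Restore the part of $H$ outside $S$, regarding it as part of $B_0$. The flows of $H$ are now exactly the unions of flows of the blocks. A ring induces a ring in each block with edges at its vertex: delete the other half-edges and add the weights of merged corners.

Every block $B$ has a nowhere-zero flow $\varphi_B$ such that
$$\sum_{v\text{ with home }B}I_v(\varphi_B)\ge\eta\sum_{v\text{ with home }B}w(v).\tag{8}$$
For a loop both sums are empty. For the root when $d(S)=0$, the extension to the ring is constant, so $I_v=w(v)$. In every other case, $U=V(B)\cap S$ satisfies (A) and (B) in $B$. Proposition 8 then gives (8), after we set the weights at the parent vertex of $B$, if any, to zero.

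Choose a parity such that the set $S'$ of vertices whose homes have depth of that parity satisfies $w(S')\ge w(S)/2$. On blocks of this parity, use the flows $\varphi_B$.

For each $v\in S'$ with child blocks, their union is admissible. On this union use the random flow of Lemma 7 for the vertex $v$. This assigns flows to all remaining blocks except possibly $B_0$, on which we use any nowhere-zero flow. Let $\varphi$ be the resulting random nowhere-zero flow of $H$.

At $v\in S'$, the first coordinate extends to $C_v$ as $x'+x''$. Here $x'$ comes from the home $B$ of $v$ and is fixed, while $x''$ comes from the child blocks. If child blocks exist, then $\mathbb E(-1)^{x''(c)}=1/9$ for each corner $c$, so
$$\mathbb E\,I_v(\varphi)\ge\Bigl|\sum_cw(c)(-1)^{x'(c)}\,\mathbb E(-1)^{x''(c)}\Bigr|=\tfrac19I_v(\varphi_B).$$
If there are none, then $I_v(\varphi)=I_v(\varphi_B)$.

By (8), the expected total imbalance is at least $\eta\,w(S')/9\ge\delta\,w(S)$. ∎

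Proposition 12 places no connectivity requirement on the graph outside $S$. This allows an induction that keeps all gains already made there.

**Proof of Theorem 3.** Use induction on $|V(H)|$, the empty graph being trivial. Choose an inclusion-minimal nonempty set $S$ with $d(S)\le4$. Such a set exists because $d(V(H))=0$. It satisfies (A), so $H[S]$ has two edge-disjoint spanning trees.

The graph $H/S$ is admissible. Remove its contracted vertex using Lemma 5, apply the induction hypothesis, and lift the flow back to $H/S$. Lemma 4 extends it to a nowhere-zero flow $\psi$ of $H$ with
$$\sum_{v\notin S}m_v(\psi)\le\tfrac14(1-\delta)\,w(V(H)\setminus S).$$

Expand every $v\notin S$, choose an extension attaining $m_v(\psi)$, and delete the corners with value zero. The resulting graph $H^+$ has a nowhere-zero flow. The rings in $S$ and the cut sizes of subsets of $S$ are unchanged.

Apply Proposition 12 to $H^+$ and $S$. Restore the deleted corners with value zero, and contract the expanded rings. We obtain a nowhere-zero flow $\varphi$ of $H$ such that
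$$m_v(\varphi)\le m_v(\psi)\quad(v\notin S),\qquad\sum_{v\in S}I_v(\varphi)\ge\delta\,w(S).$$

By (1), $\sum_{v\in S}m_v(\varphi)\le\frac14(1-\delta)w(S)$. Adding the bounds inside and outside $S$ proves Theorem 3, and with it Theorem 1. ∎
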